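\documentclass[11pt, letterpaper]{amsart}
\usepackage{amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Blow-up rates and gravitational collapse for the Hartree equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial blow-up solutions of the focusing $5$d Hartree equation with finite energy data of any size. We prove that the mass density has a limit at the blow-up time $T$, and that this limit determines the time-averaged blow-up rate, up to absolute constants, through an explicit free fall law. In particular, the averaged rate lies between $(T-t)^{-1/4}$ and $(T-t)^{-3/5}$, and it is maximal exactly when a positive mass collapses to a point. We then construct Schwartz solutions which do collapse in this way, so that the upper bound is sharp. We also construct Schwartz solutions with the rates $(T-t)^{-3/5+7/(4k)}$ for all integers $k\geq 6$, and finite energy solutions with a continuum of power rates. Each of these rates occurs for every value of the mass and energy, and thus below, at and above the mass-energy threshold.
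\end{abstract}

\maketitle

\section{Introduction}
\noindent
This paper is about the formation of singularities for the gravitational Hartree equation
\begin{equation}\label{H}
\begin{cases}
iu_t+\Delta u+V_u\,u=0,\qquad V_u=|x|^{-3}\ast|u|^2,\quad x\in\R^5,\\
u(0)=u_0\in H^1(\R^5).
\end{cases}
\end{equation}
The Cauchy problem has a unique maximal solution, whose gradient norm tends to infinity at any finite endpoint of the lifespan, see \cite{C03}. The mass and the energy
\[
M[u]=\int|u|^2,\qquad E[u]=\frac12\int|\nabla u|^2-\frac14Z(u),\quad\text{where}\quad Z(u)=\int V_u|u|^2,
\]
do not depend on time. The scaling
\begin{equation}\label{scale}
u(t,x)\mapsto\lambda^2u(\lambda^2t,\lambda x)
\end{equation}
preserves the equation, the $\dot H^{1/2}$ and $L^{5/2}$ norms, and the product $M[u]E[u]$.

Let $Q$ be the ground state of $-Q+\Delta Q+V_QQ=0$. When $M[u]E[u]<M[Q]E[Q]$, the size of the gradient decides between scattering and blow-up, see Gao \& Wu \cite{GW10} and Arora \& Roudenko \cite{AR1}. In \cite{AR2}, following \cite{DM09,DR10}, Arora \& Roudenko classified the radial solutions with $M[u]E[u]=M[Q]E[Q]$; see also Zhou \cite{Z22}. Up to symmetries, such a solution scatters in both time directions, blows up in both, or is one of three special solutions $e^{it}Q$, $Q^-$, $Q^+$, the last of which blows up in one direction. In all these works blow-up comes from a convexity argument, which does not tell how fast the solution blows up or what is left at the blow-up time. Simulations of Yang, Roudenko \& Zhao \cite{YRZ20} suggest that stable blow-up for $L^2$-supercritical Hartree equations is self-similar. Blow-up solutions with known dynamics have been constructed in the $L^2$-critical dimension four \cite{KLR09}, but we are not aware of any solution of \eqref{H} whose blow-up rate has been determined.

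More is known for the $L^2$-supercritical, energy-subcritical nonlinear Schr\"odinger equation (NLS). Self-similar blow-up was obtained in \cite{MRS10,BMR21,DS24}. Merle, Rapha\"el \& Szeftel \cite{MRS14} proved a time-averaged upper bound on the rate of radial solutions and showed that collapsing rings attain it; see also Holmer, Perelman \& Roudenko \cite{HPR15}. On formal grounds, Zakharov \& Kuznetsov \cite{ZK86} predicted for the $3$d cubic NLS a semiclassical \emph{strong} collapse, in which a positive mass reaches a point, together with a family of \emph{weak} collapses lying between the strong and the self-similar ones.

Our purpose is to establish such a picture for \eqref{H}, and to find the law that governs the rate of an arbitrary radial blow-up solution. For a solution blowing up at a time $T<\infty$, we define the averaged rate
\[
\cA(t)=\frac1{T-t}\int_t^T\|\nabla u(s)\|_{L^2}\,ds .
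\]
The first theorem has no restriction on the size of the data.

\begin{theorem}\label{thm1}
Let $u$ be a radial solution of \eqref{H} which blows up at a finite time $T>0$. Then $|u(t)|^2dx$ converges weakly, as $t\to T$, to a measure $\mu_*$ of mass $M[u]$. Set $m_*(r)=\mu_*(\{|x|\leq r\})$. For all $t$ close enough to $T$,
\begin{equation}\label{law}
\cA(t)^2\sim\int_0^\infty\min\Big\{\frac{r^2\,m_*(r)}{(T-t)^2},\ \frac{m_*(r)^2}{r^3}\Big\}\frac{dr}{r}
\end{equation}
and
\begin{equation}\label{pointwise}
\|\nabla u(t)\|_{L^2}\gtrsim\cA(t).
\end{equation}
The implicit constants are absolute.
\end{theorem}

The two entries of the minimum agree when $r^5=m_*(r)(T-t)^2$, that is, when the mass $m_*(r)$ needs a time of order $T-t$ to fall freely from the radius $r$. Thus every radial singularity, including that of $Q^+$, forms at the speed of free fall. We do not know of such a formula for the supercritical NLS. For a link between the rate and the limiting profile in the $L^2$-critical NLS near the ground state mass, see \cite{MR05}.

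\begin{corollary}\label{cor}
Let $u$ be as in Theorem \ref{thm1}.
\begin{enumerate}
\item[a.] For $t$ close to $T$,
\[
(T-t)^{-1/4}\lesssim\cA(t)\lesssim M[u]^{7/10}(T-t)^{-3/5}.
\]
The lower and upper limits of $(T-t)^{3/5}\cA(t)$ are both comparable to $m_*(0)^{7/10}$.
\item[b.] Let $0\leq\delta\leq1$ and $\nu=\frac{3-2\delta}{5-\delta}$. Then $\cA(t)\sim(T-t)^{-\nu}$ as $t\to T$ if and only if $m_*(r)\sim r^\delta$ as $r\to0$. Here the constants may depend on $u$.
\item[c.] There is an absolute $c>0$ such that $\limsup_{r\to0}m_*(r)/r\geq c$. Consequently, $\|u(t)\|_{L^{5/2}}\to\infty$ as $t\to T$.
\end{enumerate}
\end{corollary}

The last assertion is a qualitative analogue of the theorem of Merle \& Rapha\"el \cite{MR08} on the critical norm. Our second theorem shows that the upper bound in part a is attained, and that both strong and weak collapse take place.

\begin{theorem}\label{thm2}
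There is $\nu_0<\frac35$ with the following property. Let $M>0$ and $E\in\R$. For each of the functions $\Theta$ listed below, there exist $c>0$ and a radial solution $u$ of \eqref{H} with $M[u]=M$ and $E[u]=E$, which blows up at a finite time $T>0$ and satisfies
\[
\|\nabla u(t)\|_{L^2}=(c+o(1))\,\Theta(T-t)\quad\text{as}\quad t\to T.
\]
\begin{enumerate}
\item[a.] $\Theta(\tau)=\tau^{-3/5}$. In this case $m_*(0)>0$.
\item[b.] $\Theta(\tau)=\tau^{-3/5}|\log\tau|^{-\ell}$, for any $\ell>0$.
\item[c.] $\Theta(\tau)=\tau^{-\frac35+\frac7{4k}}$, for any integer $k\geq6$.
\item[d.] $\Theta(\tau)=\tau^{-\nu}$, for any $\nu\in(\nu_0,\frac35)$.
\end{enumerate}
In cases a--c, $u_0$ is a Schwartz function. In case d, $u_0\in H^3$ and has finite variance. If the energy is not prescribed, then in case a the ratio $m_*(0)/M$ can be made arbitrarily close to $1$.
\end{theorem}

In particular, the blow-up alternative of the threshold classification in \cite{AR2} contains a continuum of different dynamics. Continua of rates are familiar from energy-critical problems since \cite{KST08}, where a soliton concentrates. Here the equation is energy-subcritical and no soliton is involved. We make no claim of stability for these solutions, and we leave open whether every exponent in $[\frac14,\frac35]$ occurs, in particular the self-similar exponent $\frac14$.

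Let us describe the proofs. Theorem \ref{thm1} starts from the localized virial identity, as do \cite{OT91,MR08,MRS14}. By Newton's theorem, all its error terms are expressed through the mass in balls. That mass can be compared with $m_*$, at a cost which is a small fraction of the quantity being estimated.

The solutions of Theorem \ref{thm2} follow a collapsing cloud of dust, in which the particle with label $y$ is located at
\[
x=\big(T-t+g(|y|^2)\big)^{2/5}\,y .
\]
If $g(z)=z^k$, the core has size $(T-t)^{\frac25+\frac1{2k}}$, which exceeds the dispersive length $(T-t)^{1/2}$ when $k>5$. Dispersion can then be treated by an expansion in Lagrangian variables. We take the idea of such an expansion from Guo, Had\v zi\'c \& Jang \cite{GHJ21}, who treated the pressure in the Euler--Poisson system in this way. A fluid singularity dominating dispersion also underlies the work \cite{MRRS22} on the defocusing NLS. To obtain a true solution we integrate away from the singular time and use compactness, as in \cite{M90,CMZ19}. The obstacle is that the nonlocal term of the linearized equation can be as large as $(T-t)^{-6/5}$, so that a direct Gronwall argument loses an exponential factor. We reduce this loss to a fixed power of $T-t$ by a modulated energy in the spirit of Brenier \cite{B00}, written for the quotient of the solution by its approximation as in \cite{LM99}.
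\smallskip

Section \ref{S:law} contains the proofs of Theorem \ref{thm1} and Corollary \ref{cor}. Approximate solutions are built in Section \ref{S:approx} and corrected to exact ones in Section \ref{S:exact}. Their rates and energies are computed in Section \ref{S:end}, which completes the proof of Theorem \ref{thm2}.
\smallskip

\textbf{Notation.} We write $\|\cdot\|_p$ for the norm of $L^p(\R^5)$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and
\[
\|f\|_{\Sigma^n}=\|f\|_{H^n}+\|\langle x\rangle^nf\|_2 .
\]
We use the standard fact that a solution of \eqref{H} with data in $\Sigma^n$ remains in $\Sigma^n$ during its lifespan. The relation $X\lesssim Y$ means $X\leq CY$, and $X\sim Y$ means that also $Y\lesssim X$.

\section{The free fall law}\label{S:law}
\noindent
Throughout this section $u$ is as in Theorem \ref{thm1}, and constants are absolute unless stated otherwise. Put
\[
K(t)=\|\nabla u(t)\|_2^2,\qquad m(t,r)=\int_{|x|\leq r}|u(t)|^2,\qquad D(\tau)=\int_{T-\tau}^TK(t)^{1/2}\,dt .
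\]
Newton's theorem \cite[Theorem 9.7]{LL01} gives
\begin{equation}\label{newton}
\partial_rV_u=-\frac{3m}{r^4},\qquad Z(u)=2\int\frac{m(t,|x|)}{|x|^3}|u|^2\,dx=3\int_0^\infty\frac{m^2}{r^4}\,dr .
\end{equation}
We only consider times so close to $T$ that $K\geq24|E[u]|$. Then
\begin{equation}\label{KZ}
Z(u)\leq3K,\qquad 8K-6Z(u)=24E[u]-4K\leq-3K .
\end{equation}

We recall the proof of the scaling lower bound. The Hardy--Littlewood--Sobolev and Sobolev inequalities give $\|V_u\|_5+\|\nabla V_u\|_{5/2}\lesssim K$, hence $\|\nabla(V_uu)\|_{10/7}\lesssim K^{3/2}$. By the endpoint Strichartz estimate \cite{KT98}, for $t<t'<T$,
\[
\sup_{[t,t']}K^{1/2}\leq K(t)^{1/2}+C(T-t)^{1/2}\sup_{[t,t']}K^{3/2}.
\]
If $(T-t)K(t)^2$ were small, $K$ would stay bounded up to $T$ by continuity. Hence there is an absolute $c_0>0$ such that
\begin{equation}\label{lower}
K(t)\gtrsim(T-t)^{-1/2},\qquad D(\tau)^2\geq c_0^7\,\tau^{3/2}.
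\end{equation}

\subsection{The localized virial estimate}

\begin{lemma}\label{L:virial}
Let $\tau>0$ be small and $R\geq c_0\sqrt\tau$. Define
\[
\bar m(r)=\sup_{T-\tau\leq t<T}m(t,r),\qquad Y=\tau^2\int_R^\infty\frac{\bar m^2}{r^4}\,dr,\qquad H=\Big(\frac{R^7\,Y}{\tau^2}\Big)^{1/2}+Y .
\]
Then
\begin{equation}\label{vir}
D(\tau/2)^2\lesssim H,\qquad D(\tau)^2\lesssim H+\tau^2K(T-\tau).
\end{equation}
\end{lemma}

\begin{proof}
Fix a smooth function $\varphi$ with $\varphi(r)=r^2$ for $r\leq1$, $\varphi''\leq2$, and $\varphi(r)=0$ for $r\geq C_0$. For $\rho>0$ let $\varphi_\rho=\rho^2\varphi(|x|/\rho)$ and $I(t)=\int\varphi_\rho|u|^2$. For radial solutions the virial identity reads
\[
I''=4\int\varphi_\rho''\,|\nabla u|^2-\int\Delta^2\varphi_\rho\,|u|^2+2\int\varphi_\rho'\,\partial_rV_u\,|u|^2 .
\]
The function $\varphi_\rho'-2r$ is $O(r)$ and vanishes for $r\leq\rho$. An integration by parts gives $\int_\rho^\infty r^{-3}m\,\partial_rm\,dr\leq\frac32\int_\rho^\infty r^{-4}m^2\,dr$. Thus \eqref{newton} and \eqref{KZ} imply, on $[T-\tau,T)$,
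\begin{equation}\label{vir1}
3K\leq-I''+C\rho^{-2}\bar m(C_0\rho)+C\int_\rho^\infty\frac{\bar m^2}{r^4}\,dr .
\end{equation}
We also have $|I|\lesssim\rho^2\bar m(C_0\rho)$ and $|I'|\lesssim\rho\,\bar m(C_0\rho)^{1/2}K^{1/2}$.

For $j\geq0$ take $s=2^{-j}\tau$ and $\rho=2^{-2j/5}R$, so that $\rho\geq c_0\sqrt s$. Let $\omega\in C_c^\infty((\frac14,2))$ be nonnegative and equal to $1$ on $[\frac12,1]$. We multiply \eqref{vir1} by $s\,\omega((T-t)/s)$, integrate over $[T-\tau,T)$ and move both derivatives from $I$ to the cutoff. For $j\geq1$ there are no boundary terms, and the Cauchy--Schwarz inequality yields
\begin{align*}
\Big(\int_{T-s}^{T-s/2}K^{1/2}\,dt\Big)^2&\lesssim\rho^2\bar m(C_0\rho)+s^2\int_\rho^\infty\frac{\bar m^2}{r^4}\,dr\\
&\leq2^{-4j/5}\big(R^2\bar m(C_0R)+Y\big).
\end{align*}
In the last step we rescaled $r$ and used that $\bar m$ is nondecreasing. Monotonicity also gives $\tau^2R^{-3}\bar m(C_0R)^2\lesssim Y$, so the last bracket is $O(H)$. Taking square roots and summing over $j\geq1$ proves the first estimate. For $j=0$ there is in addition a boundary term at $t=T-\tau$, of size
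\[
|I|+\tau|I'|\lesssim R^2\bar m(C_0R)+\tau^2K(T-\tau).
\]
This gives the second estimate.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Since $\bar m\leq M[u]$, Lemma \ref{L:virial} shows that $D(\tau)<\infty$. For a bounded real Lipschitz function $f$,
\[
\frac d{dt}\int f|u|^2=2\Im\int\bar u\,\nabla u\cdot\nabla f ,
\]
and the right-hand side is integrable up to $T$. Cutoffs at large radii show that no mass escapes to infinity, so the limit $\mu_*$ exists and has mass $M[u]$. We set $m(T,r)=m_*(r)$.

Applied to $f^2$, the same identity gives $|\frac d{dt}\|fu\|_2|\leq2\|\nabla f\|_\infty K^{1/2}$. Let $L\geq2$, and choose $f$ equal to $1$ for $|x|\leq r$, to $0$ for $|x|\geq Lr$, and affine in $|x|$ in between. We obtain
\begin{equation}\label{transport}
m(t,r)^{1/2}\leq m(t',Lr)^{1/2}+\frac{4D(\tau)}{Lr}\qquad\text{for all }t,t'\in[T-\tau,T].
\end{equation}
The estimate \eqref{law} is the statement $D(\tau)^2\sim\Phi(\tau)$, where
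\[
\Phi(\tau)=\int_0^\infty\min\big\{r^2m_*(r),\ \tau^2r^{-3}m_*(r)^2\big\}\frac{dr}r .
\]
Below we abbreviate $D=D(\tau)$.
\smallskip

{\bf Step 1:} {\it The bound $\Phi\lesssim D^2$.} Let $R_0$ be the infimum of the radii for which $r^2m_*(r)\geq16D^2$. Since $m_*$ is nondecreasing, the interval $(0,R_0)$ contributes at most $8D^2$ to $\Phi(\tau)$. For $r>R_0$ and $T-\tau\leq t<T$, \eqref{transport} with $L=2$ gives $m(t,2r)\geq m_*(r)/4$. By \eqref{newton} and \eqref{KZ},
\[
K(t)\gtrsim\int_{R_0}^\infty\frac{m_*^2}{r^4}\,dr\qquad\text{for }T-\tau\leq t<T .
\]
Hence the interval $(R_0,\infty)$ also contributes $O(D^2)$.
\smallskip

{\bf Step 2:} {\it The pointwise bound.} From now on we choose $R$ in Lemma \ref{L:virial} by
\[
R^7=\tau^2D^2 ,
\]
which is allowed by \eqref{lower}. Then $H=DY^{1/2}+Y$. By \eqref{transport}, for any $t'\in[T-\tau,T]$ and $L\geq2$,
\begin{equation}\label{Ybound}
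Y\lesssim L^3\tau^2\int_R^\infty\frac{m(t',r)^2}{r^4}\,dr+L^{-4}D^2 .
\end{equation}
For $t'=T-\tau$ the integral is at most $K(T-\tau)$. The second estimate in \eqref{vir} and Young's inequality give
\[
D^2\lesssim Y+\tau^2K(T-\tau)\lesssim L^3\tau^2K(T-\tau)+L^{-4}D^2 .
\]
Taking $L$ to be a large absolute constant proves \eqref{pointwise}.
\smallskip

{\bf Step 3:} {\it The bound $D^2\lesssim\Phi$.} We claim that
\begin{equation}\label{iter}
D(\tau/2)^2\leq\tfrac18D(\tau)^2+C\Phi(\tau).
\end{equation}
Let $\epsilon>0$ be a small absolute constant. If $\Phi(\tau)>\epsilon D^2$, then \eqref{iter} holds with $C=1/\epsilon$. Assume that $\Phi(\tau)\leq\epsilon D^2$.

Suppose that $\tau^2m_*(r_0)\geq r_0^5$ for some $r_0\geq R$. Then on $[r_0,2r_0]$ both entries of the minimum defining $\Phi$ are at least $r_0^7/(8\tau^2)\geq D^2/8$, which is impossible for small $\epsilon$. So the minimum equals its second entry for all $r\geq R$, and \eqref{Ybound} with $t'=T$ gives $Y\lesssim(L^3\epsilon+L^{-4})D^2$. We choose $L$ large and then $\epsilon$ small. The first estimate in \eqref{vir} now gives $D(\tau/2)^2\leq D^2/8$, and \eqref{iter} is proved.

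We iterate \eqref{iter} from $\tau$ up to a fixed scale. Since $\Phi(2\tau)\leq4\Phi(\tau)$,
\[
D(\tau)^2\leq C\sum_{j\geq0}8^{-j}\Phi(2^{j+1}\tau)+C(u)\tau^3\leq8C\,\Phi(\tau)+C(u)\tau^3 .
\]
By \eqref{lower}, the last term is absorbed by the left-hand side for small $\tau$. \qed

\subsection{Proof of Corollary \ref{cor}}
Let $\delta$ and $\nu$ be as in part b. Put $r_\tau=\tau^{2/(5-\delta)}$ and $n_\tau(s)=r_\tau^{-\delta}m_*(r_\tau s)$. After the change of variables $r=r_\tau s$, \eqref{law} becomes
\begin{equation}\label{J}
\tau^{2\nu}\cA(T-\tau)^2\sim J_\tau:=\int_0^\infty\min\big\{s^2n_\tau(s),\ s^{-3}n_\tau(s)^2\big\}\frac{ds}s .
\end{equation}
For $\delta=0$ we have $J_\tau\leq\frac56M[u]^{7/5}$, and $J_\tau\to\frac56m_*(0)^{7/5}$ by dominated convergence. Together with \eqref{lower}, this proves part a.

For part b, note that $J_\tau\gtrsim\min\{n_\tau(1),n_\tau(1)^2\}$. Thus $J_\tau\lesssim1$ implies $m_*(r)\lesssim r^\delta$, and $m_*(r)\gtrsim r^\delta$ implies $J_\tau\gtrsim1$. Conversely, let $m_*(r)\lesssim r^\delta$. Then the minimum in \eqref{J} is bounded by $C\min\{s^{2+\delta},s^{2\delta-3}\}$. Hence $J_\tau\lesssim1$, and the contribution of $s\notin[L^{-1},L]$ is uniformly small for large $L$. If moreover $J_\tau\gtrsim1$, then $n_\tau(L)\gtrsim1$ for a fixed $L$, which means that $m_*(r)\gtrsim r^\delta$.

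For part c, take $\delta=1$, so that $J_\tau\gtrsim1$ by \eqref{lower}. If $A=\limsup_{r\to0}m_*(r)/r$ is finite, the same domination gives $\limsup J_\tau\lesssim A^{7/4}$. Hence $A\gtrsim1$. Finally, if $u(t)$ were bounded in $L^{5/2}$ along a sequence $t\to T$, then $\mu_*$ would have a density in $L^{5/4}$. H\"older's inequality would give $m_*(r)=o(r)$, a contradiction. \qed

\section{Approximate solutions}\label{S:approx}
\noindent
If $u(t)$ solves \eqref{H}, so does $\bar u(T-t)$. We therefore place the singularity at $t=0$ and work with small $t>0$.

\subsection{Linearized equation around free fall}
The construction depends on three smooth functions $g$, $\varrho$, $b$ of the variable $z=|y|^2\geq0$, where $y\in\R^5$. Constants may depend on them.

The function $g$ is nondecreasing, with $g(0)=0$ and $g=1$ on $[2,\infty)$. It is of one of two types.
\begin{enumerate}
\item[(P)] $g(z)=z^k$ near $0$, with an integer $k\geq6$. We put $\kappa=1/k$.
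\item[(F)] $|g^{(n)}|\leq C_{n,\varepsilon}\,g^{1-\varepsilon}$ for all $n$ and $0<\varepsilon<1$. We put $\kappa=0$.
\end{enumerate}
The reference density satisfies $0<\varrho\leq\varrho_0:=\frac3{40\pi^2}$. It equals $\varrho_0$ near the set $\{g=0\}$ and has the form $Ce^{-cz}$ for large $z$. The function $b$ vanishes on $[0,3]$ and is constant for large $z$; it only serves to adjust the energy. We set
\[
\theta=t+g(z),\qquad q(z)=\frac{25}{|y|^5}\int_{|y'|\leq|y|}\varrho\,dy',\qquad\sigma=\frac25-2\kappa\geq\frac1{15}.
\]
The value of $\varrho_0$ is chosen so that $q=1$ near $\{g=0\}$.

We look for $U=ae^{i\psi}$ whose density $a^2$ and velocity $v=2\nabla\psi$ come from a radial flow:
\begin{equation}\label{flow}
x=\chi(t,z)\,y,\qquad a^2\,dx=\varrho\,dy,\qquad v=\chi_t\,y,\qquad\chi=\theta^{2/5}(1+\eta).
\end{equation}
Here $\eta$ is the unknown. Let $\Lambda=y\cdot\nabla_y=2z\partial_z$. The radial derivative of the flow is
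\[
\chi+\Lambda\chi=\theta^{2/5}B,\qquad B=\gamma(1+\eta)+\Lambda\eta,\qquad\gamma=1+\frac{2\Lambda g}{5\theta}\geq1 .
\]
We will always have
\begin{equation}\label{small}
|\eta|+|\Lambda\eta|\leq\tfrac14 .
\end{equation}
Then $B\geq\gamma/2$, the map $y\mapsto x$ is a diffeomorphism, and $\partial_t(a^2)+\dv(a^2v)=0$. On radial functions $\nabla_x=x\,\cD$, where
\[
\cD=\frac{2}{\theta^{4/5}(1+\eta)B}\,\partial_z .
\]
The Jacobian of the flow is $\theta^2(1+\eta)^4B$. Hence $l=\log a$ satisfies
\begin{equation}\label{l}
\begin{gathered}
l=\tfrac12\log\varrho-\log\theta-2\log(1+\eta)-\tfrac12\log B,\\
\frac{\Delta a}a=|x|^2\big(\cD^2l+(\cD l)^2\big)+5\,\cD l .
\end{gathered}
\end{equation}
The continuity equation implies
\begin{equation}\label{Ueq}
iU_t+\Delta U+V_UU=-\cE U,\qquad\cE=\psi_t+|\nabla\psi|^2-V_U-\frac{\Delta a}a .
\end{equation}
The phase $\psi$ is determined by $v$ up to a function of $t$, which we choose so that $\cE(t,0)=0$. We have $2\nabla(\psi_t+|\nabla\psi|^2)=v_t+v\cdot\nabla v=\chi_{tt}y$, and $2\nabla V_U=-\frac6{25}q\chi^{-4}y$ by \eqref{newton}. Inserting the form of $\chi$ gives
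\begin{equation}\label{gradE}
2\nabla\cE=\theta^{-8/5}\cF(\eta)\,y,\qquad\cF(\eta)=\cL\eta+\cR(\eta),
\end{equation}
where
\begin{align*}
\cL\eta&=\theta^2\eta_{tt}+\tfrac45\theta\eta_t-\tfrac65\eta=(\theta\partial_t+1)(\theta\partial_t-\tfrac65)\eta,\\
\cR(\eta)&=\tfrac6{25}\big(q(1+\eta)^{-4}-1+4\eta\big)-2\theta^2(1+\eta)\,\cD\Big(\frac{\Delta a}a\Big).
\end{align*}
The remainder $\cR$ contains four derivatives in $z$ and none in $t$.

For $\lambda\in\R$, let $\Gamma^\lambda$ be the class of functions of $0<t\leq t_0$ and $z\geq0$ (with $t_0\leq1$) whose $z$-derivatives are continuous and satisfy
\begin{equation}\label{class}
|\partial_z^nf|\leq C_{n,\varepsilon}\,\theta^{\lambda-\kappa n-\varepsilon}(1+z)^{-n}\qquad\text{for all }n\geq0,\ \varepsilon>0 .
\end{equation}
Put $\Gamma^\infty=\bigcap_\lambda\Gamma^\lambda$. The index $\lambda$ plays no role away from the set $\{\theta=0\}$, and $\Gamma^\lambda\Gamma^{\lambda'}\subset\Gamma^{\lambda+\lambda'}$. For both types of $g$, the chain rule gives
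\[
\theta^\lambda\in\Gamma^\lambda,\qquad\log\theta\in\Gamma^0,\qquad\frac z{1+z}\in\Gamma^\kappa,\qquad q-1\in\Gamma^\infty .
\]
In particular, $\Lambda$ preserves each class, and $\gamma\in\Gamma^0$.

\begin{lemma}\label{L:R}
We have $\cR(0)\in\Gamma^\sigma$. Let $\eta,\tilde\eta\in\Gamma^\sigma$ satisfy \eqref{small}, and let $\eta-\tilde\eta\in t^j\Gamma^\lambda$ with $j\geq0$. Then $\cR(\eta)-\cR(\tilde\eta)\in t^j\Gamma^{\lambda+\sigma}$.
\end{lemma}

\begin{proof}
The first term of $\cR$ equals $\frac6{25}(q-1)$ at $\eta=0$, and its derivative in $\eta$ is $\frac{24}{25}(1-q(1+\eta)^{-5})\in\Gamma^\sigma$. So it satisfies both claims.

The second term depends on $\eta$ only through the functions
\begin{equation}\label{factors}
(1+\eta)^{\pm1},\qquad B^{-1},\qquad\log(1+\eta),\qquad\log B ,
\end{equation}
which belong to $\Gamma^0$ because $B\geq\frac12$. Let $p=\frac45+\kappa$. Then $\cD$ maps $(1+z)^i\Gamma^\lambda$ to $(1+z)^{i-1}\Gamma^{\lambda-p}$, while $|x|^2=z\chi^2\in(1+z)\Gamma^p$ and $l\in(1+z)\Gamma^0$. By \eqref{l},
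\begin{equation}\label{count}
\cD l\in\Gamma^{-p},\qquad\frac{\Delta a}a\in(1+z)\Gamma^{-p},\qquad\theta^2\,\cD\Big(\frac{\Delta a}a\Big)\in\Gamma^{2-2p}=\Gamma^\sigma .
\end{equation}
When $\eta$ is replaced by $\tilde\eta$, each function in \eqref{factors} changes by an element of $t^j\Gamma^\lambda$. We replace these functions one occurrence at a time and repeat the count \eqref{count}. This gives the difference estimate.
\end{proof}

Next we invert $\cL$. Integration from $t=0$ would create a singularity at $z=0$ in case (P), so the constants of integration have to be chosen with care.

\begin{lemma}\label{L:L}
Restrict all functions to $0<t\leq1$, $0\leq z\leq2$. For every $\lambda\in\R$ and $f\in\Gamma^\lambda$, there is a solution of $\cL h=f$ with $(\theta\partial_t)^ih\in\Gamma^\lambda$ for $i=0,1,2$.
\end{lemma}

\begin{proof}
We first show that, for any $\lambda$, every $f\in\Gamma^{\lambda-1}$ has an antiderivative $F\in\Gamma^\lambda$ with respect to $t$. If $\lambda-\kappa n>0$ for all $n$, then $F=\int_0^tf\,ds$ works. Otherwise, let $n_1\geq0$ be the smallest integer with $\lambda-\kappa n_1\leq0$, and put
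\[
F(t,z)=-\int_t^1f(s,z)\,ds+\sum_{n<n_1}\frac{z^n}{n!}\int_0^1\partial_z^nf(s,0)\,ds .
\]
For $n\geq n_1$ the sum does not contribute to $\partial_z^nF$, and \eqref{class} follows by integration in $s$. Indices $n<n_1$ occur only in case (P). For them $d=\lambda-\kappa n-\varepsilon$ is positive if $\varepsilon$ is small, and
\[
\partial_z^nF(t,0)=\int_0^t\partial_z^nf(s,0)\,ds=O(t^d).
\]
Since $\theta^\kappa\sim t^\kappa+z$, we also have $\int_0^z\theta(t,z')^{d-\kappa}\,dz'\lesssim\theta(t,z)^d$. So the bound for $\partial_z^{n+1}F$ implies the one for $\partial_z^nF$, and $F\in\Gamma^\lambda$ by descending induction.

Now let $f\in\Gamma^\lambda$. Choose antiderivatives $F_1\in\Gamma^{\lambda-6/5}$ of $\theta^{-11/5}f$ and $F_2\in\Gamma^{\lambda+1}$ of $f$. Then
\[
h=\tfrac5{11}\big(\theta^{6/5}F_1-\theta^{-1}F_2\big)
\]
solves $\cL h=f$, and $\theta h_t=\frac5{11}(\frac65\theta^{6/5}F_1+\theta^{-1}F_2)$. The equation controls the second derivative.
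\end{proof}

\subsection{Construction of the flow}

\begin{proposition}\label{P:eta}
There exist $t_0>0$ and a function $\eta$ satisfying \eqref{small}, of class $C^2$ in $t$, such that
\[
\eta,\ \theta\eta_t\in\Gamma^\sigma,\qquad\cF(\eta)\in t^N\Gamma^\infty\quad\text{for every }N .
\]
On $\{z\geq2\}$ we have $\eta-tb\in t^2\Gamma^\infty$ and $\eta_t-b\in t\Gamma^\infty$.
\end{proposition}

\begin{proof}
Fix a smooth cutoff $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
\smallskip

{\bf Step 1:} {\it An error which is flat in $\theta$.} Let $\eta_0=0$. Suppose that $j\geq1$ and $\cF(\eta_{j-1})\in\Gamma^{j\sigma}$, which is true for $j=1$. Let $h_j\in\Gamma^{j\sigma}$ solve $\cL h_j=-\cF(\eta_{j-1})$ for $z\leq2$, as in Lemma \ref{L:L}. Put
\[
\eta_j=\eta_{j-1}+\tilde h_j,\qquad\tilde h_j=\zeta(\theta/\tau_j)h_j,\qquad0<\tau_j\leq\tfrac14 .
\]
The correction is supported in $\{z<2\}$. The cutoffs and their $\theta\partial_t$-derivatives are bounded in $\Gamma^0$ uniformly in $\tau_j$. We can therefore choose $\tau_j$ so small that $|\tilde h_j|+|\Lambda\tilde h_j|\leq2^{-j-3}$ and
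\[
|\partial_z^n(\theta\partial_t)^i\tilde h_j|\leq2^{-j}\theta^{(j-\frac12)\sigma-\kappa n}\qquad\text{for }n\leq j,\ i\leq2 .
\]
The cutoff equals $1$ for small $\theta$, so $\cF(\eta_{j-1})+\cL\tilde h_j\in\Gamma^\infty$. Lemma \ref{L:R} gives $\cF(\eta_j)\in\Gamma^{(j+1)\sigma}$, and the induction continues.

The sum $\eta_\infty=\sum_j\tilde h_j$ satisfies \eqref{small} with $\frac18$ in place of $\frac14$. Moreover, $(\theta\partial_t)^i(\eta_\infty-\eta_j)\in\Gamma^{(j+1)\sigma}$ for $i\leq2$ and all $j\geq0$. By Lemma \ref{L:R}, $\cF(\eta_\infty)\in\Gamma^\infty$.
\smallskip

{\bf Step 2:} {\it An error which is flat in $t$.} Let $\eta^0=\eta_\infty+tb$, and take $t_0\leq\frac12$ with $t_0(|b|+|\Lambda b|)\leq\frac1{16}$. Since $\theta\geq1$ on the support of $b$, we still have $\cF(\eta^0)\in\Gamma^\infty$. Suppose that $\cF(\eta^j)\in t^j\Gamma^\infty$, and define
\[
h^j=-\int_0^t(t-s)\,\big(\theta^{-2}\cF(\eta^j)\big)(s,z)\,ds,\qquad\eta^{j+1}=\eta^j+\zeta(t/\tau_j')\,h^j .
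\]
Then $\partial_t^ih^j\in t^{j+2-i}\Gamma^\infty$ for $i\leq2$. For small $t$ the term $\theta^2h^j_{tt}$ cancels $\cF(\eta^j)$, so Lemma \ref{L:R} gives $\cF(\eta^{j+1})\in t^{j+1}\Gamma^\infty$. We choose $\tau_j'$ so small that
\[
|\partial_z^n(t\partial_t)^i(\eta^{j+1}-\eta^j)|\leq2^{-j-7}\,t^{j+1}\theta^j(1+z)^{-n}\qquad\text{for }n\leq j+1,\ i\leq2 .
\]
This preserves \eqref{small}. The limit $\eta$ of the sequence satisfies $(t\partial_t)^i(\eta-\eta^j)\in t^{j+2}\Gamma^\infty$ for $i\leq2$ and all $j$, which implies all the claims.
\end{proof}

\subsection{Estimates in the original variables}

\begin{proposition}\label{P:U}
Let $U$ be defined by \eqref{flow}, with $\eta$ from Proposition \ref{P:eta}. There is $c>0$ such that, for small $t$, all multi-indices $\alpha$ and all $N$,
\begin{gather}
\|U\|_\infty\leq t^{-1},\qquad\|\nabla v\|_\infty\leq3t^{-1},\label{U1}\\
|U|\lesssim t^{-1}e^{-c|x|^2},\qquad|\partial^\alpha U|\lesssim t^{-|\alpha|-1}\langle x\rangle^{|\alpha|}|U|,\label{U2}\\
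|\partial^\alpha\nabla\cE|\lesssim t^N\langle x\rangle^{|\alpha|+1},\qquad\cE(t,0)=0.\label{U3}
\end{gather}
Here $\nabla v$ is measured in the operator norm.
\end{proposition}

\begin{proof}
We have $|U|^2=\varrho\,\theta^{-2}(1+\eta)^{-4}B^{-1}\leq7\varrho\,t^{-2}$ and $|x|\leq2|y|$. This gives both bounds on $|U|$. The matrix $\nabla v$ is symmetric, with eigenvalues
\[
\frac2{5\theta}+\frac{\eta_t}{1+\eta}\qquad\text{and}\qquad\frac2{5\theta}+\frac{\gamma_t(1+\eta)+\gamma\eta_t+\Lambda\eta_t}{B}.
\]
We know that $|\gamma_t|\leq\gamma/\theta$, $B\geq\gamma/2\geq\frac12$ and $t(|\eta_t|+|\Lambda\eta_t|)\lesssim t^{\sigma/2}$. So both eigenvalues are at most $(\frac25+\frac52+o(1))t^{-1}$ in modulus, which proves \eqref{U1}.

Next, $\cD U/U=\cD l+i\chi_t/(2\chi)\in\Gamma^{-1}$, and $\cD$ maps $\Gamma^\lambda$ into $\Gamma^{\lambda-1}$. Hence $\cD^nU/U\in\Gamma^{-n}$. By \eqref{gradE}, $\cD\cE=\frac12\theta^{-2}(1+\eta)^{-1}\cF(\eta)\in t^N\Gamma^\infty$. Since $\nabla_x=x\cD$, the remaining bounds follow.
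\end{proof}

The continuum of power rates requires a version with limited smoothness.

\begin{lemma}\label{L:finite}
For every integer $N\geq1$ there is $k_0$ with the following property. Let $k\geq k_0$ be real, and let $g$ be as in (P), smooth for $z>0$. Then there is $\eta$ for which \eqref{U1}--\eqref{U3} hold with this $N$ and $|\alpha|\leq10$. It satisfies \eqref{small} and the bounds on $\eta$ and $\eta_t$ of Proposition \ref{P:eta}, with \eqref{class} restricted to $n\leq20$.
\end{lemma}

\begin{proof}
We require \eqref{class} only up to a finite order $n\leq n_0$. If $k\geq n_0$, the powers of $\theta$ satisfy these bounds. Lemma \ref{L:R} holds with a loss of four derivatives. Lemma \ref{L:L} holds without loss; in its proof we take $F=\int_0^tf\,ds$ whenever $\lambda-\kappa n>0$ for all the orders $n$ under consideration.

We stop Step 1 when the error belongs to $\Gamma^{2N+20}$. Since $\sigma\geq\frac1{15}$, this takes at most $15(2N+20)$ iterations. Since $\kappa n\leq1$, an iteration of Step 2 takes an error in $t^j\Gamma^\lambda$, $\lambda>3$, to an error in $t^{j+1}\Gamma^{\lambda-2}$, with a correction satisfying $\partial_t^ih^j\in t^{j+2-i}\Gamma^{\lambda-2}$. After $N$ such iterations $\cF(\eta)\in t^N\Gamma^{20}$, which suffices for the proof of Proposition \ref{P:U} when $|\alpha|\leq10$. The total number of iterations is at most $31N+300$, independently of $k$. We may thus take $k_0=n_0=4(31N+300)+30$.
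\end{proof}

\section{Exact solutions near an approximate solution}\label{S:exact}
\noindent
The number $N_0$ below must not depend on $U$. This is the reason for the explicit constants in \eqref{U1}.

\begin{proposition}\label{P:exact}
There is an absolute integer $N_0$ with the following property. Let $U$ be given by Proposition \ref{P:U}, or by Lemma \ref{L:finite} with $N=N_0$. Then there exist $t_*>0$ and a radial solution $u$ of the equation in \eqref{H} on $(0,t_*]$ such that
\begin{equation}\label{close}
\|u(t)-U(t)\|_{\Sigma^3}\leq t^{20}.
\end{equation}
In the first case, $u(t)$ is a Schwartz function for every $t\in(0,t_*]$.
\end{proposition}

\begin{proof}
Let $t_j\downarrow0$, let $u=u_j$ be the solution with $u(t_j)=U(t_j)$, and put
\[
w=u-U,\qquad W=V_u-V_U .
\]
Fix $n\geq3$. We take $n=3$ if $U$ comes from Lemma \ref{L:finite}. We argue by continuity on a time interval starting at $t_j$, on which we assume that $t$ is small and
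\begin{equation}\label{boot}
\|w(t)\|_{\Sigma^n}\leq t^\beta .
\end{equation}
The exponent $\beta\geq20$ is chosen in Step 2. No constant below depends on $j$. By \eqref{U1} and the Sobolev embedding, $\|u\|_\infty\leq2/t$. Since $u(t)\in\Sigma^{10}$, the bounds \eqref{U2} justify the integrations by parts that follow.
\smallskip

{\bf Step 1:} {\it The modulated energy.} The function $U$ does not vanish. By \eqref{Ueq}, the quotient $\phi=u/U$ solves
\begin{equation}\label{phi}
\phi_t+v\cdot\nabla\phi=ia^{-2}\dv(a^2\nabla\phi)+i(W-\cE)\phi .
\end{equation}
Define
\[
X_1=\|a\nabla\phi\|_2,\qquad X_2=\|\nabla W\|_2,\qquad P=a^2\Im(\bar\phi\nabla\phi),
\]
and note that $|P|\leq|u|\,|a\nabla\phi|$. We take the gradient of \eqref{phi}, multiply by $a^2\nabla\bar\phi$, integrate and take real parts. The second order term contributes $-\Re\,i\int a^{-2}|\dv(a^2\nabla\phi)|^2=0$. Using the continuity equation for $a^2$, we find
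\[
\frac12\frac d{dt}X_1^2=-\Re\sum_{i,k}\int a^2\,\partial_iv_k\,\partial_k\phi\,\partial_i\bar\phi+\int\nabla(W-\cE)\cdot P .
\]
The difference $f=|u|^2-a^2$ satisfies $f_t+\dv(fv+2P)=0$ and $-\Delta W=8\pi^2f$. Therefore
\begin{align*}
\frac12\frac d{dt}X_2^2&=8\pi^2\int\nabla W\cdot(fv+2P)\\
&=\int\Big(\sum_{i,k}\partial_iv_k\,\partial_iW\,\partial_kW-\frac12\dv v\,|\nabla W|^2\Big)+16\pi^2\int\nabla W\cdot P .
\end{align*}
There is no boundary term, because $v=O(|x|)$ and $\nabla W=O(|x|^{-4})$.

By \eqref{U2}, \eqref{U3} and \eqref{boot}, $\|u\nabla\cE\|_2\lesssim t^{N-1}$. Thus $X=(X_1^2+X_2^2)^{1/2}$ satisfies
\[
X'\leq C_1t^{-1}X+Ct^{N-1},\qquad X(t_j)=0,
\]
where $C_1$ is absolute by \eqref{U1}. If $N>C_1$, integration gives $X\lesssim t^N$.

The difference $w$ solves
\begin{equation}\label{w}
iw_t+\Delta w+V_uw=-(W-\cE)U .
\end{equation}
Since $\|W\|_{10/3}\lesssim X_2$ and $V_u$ is real, we conclude that
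\begin{equation}\label{L2}
\|\langle x\rangle^n(W-\cE)U\|_2\lesssim t^{N-1},\qquad\|w\|_2\lesssim t^N .
\end{equation}

{\bf Step 2:} {\it Higher norms.} The symbol $|\xi|^{-2}$ is locally square integrable in $\R^5$, so
\[
\||x|^{-3}\ast F\|_{H^n}\lesssim\|F\|_1+\|F\|_{H^{n-2}} .
\]
We apply this to $F=2\Re(\bar Uw)+|w|^2$ and use \eqref{U2}. With $A$ depending only on $n$, we get
\[
\|W\|_{H^n}\lesssim t^{-A}\|w\|_{H^{n-2}}+\|w\|_{H^n}^2,\qquad\|V_U\|_{W^{n,\infty}}+\|U\|_{H^n}\lesssim t^{-A}.
\]
We write $V_u=V_U+W$ in \eqref{w} and perform the $H^n$ energy estimate. The real potential $V_U$ enters only through commutators, which contain at most $n-1$ derivatives of $w$. Since $H^n$ is an algebra and $\|w\|_{H^n}\leq1$,
\[
\frac d{dt}\|w\|_{H^n}\lesssim t^{-A_n}\big(\|w\|_{H^{n-1}}+\|w\|_{H^n}^2+t^N\big),
\]
where $A_n\geq20$ depends only on $n$. From \eqref{w} and \eqref{L2} we also have
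\[
\frac d{dt}\|\langle x\rangle^nw\|_2\lesssim\|\langle x\rangle^{n-1}\nabla w\|_2+t^{N-1}\lesssim\|w\|_{\Sigma^n}+t^{N-1}.
\]
Interpolation between \eqref{L2} and \eqref{boot} gives $\|w\|_{H^{n-1}}\lesssim t^{N/n}$. We now choose
\[
\beta=A_n,\qquad N>\max\{C_1,\,2nA_n\}.
\]
Then $\frac d{dt}\|w\|_{\Sigma^n}\lesssim t^\beta$, so $\|w\|_{\Sigma^n}\leq Ct^{\beta+1}$. This improves \eqref{boot} for small $t$. Hence $u_j$ exists and satisfies \eqref{boot} on $[t_j,t_*(n)]$, with $t_*(n)>0$ independent of $j$. We let $N_0$ be an integer $N$ admissible for $n=3$, and put $t_*=t_*(3)$.
\smallskip

{\bf Step 3:} {\it Compactness.} The sequence $u_j(t_*)$ is bounded in $\Sigma^3$, so a subsequence converges in $H^1$. Let $u$ be the solution which takes the limit value at $t_*$. The $u_j$ are uniformly bounded in $H^1$ on compact subsets of $(0,t_*]$. By continuous dependence, $u$ is defined on $(0,t_*]$ and $u_j(t)\to u(t)$ in $H^1$. The bound \eqref{boot} passes to the limit by weak lower semicontinuity, which gives \eqref{close}.

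If $U$ comes from Proposition \ref{P:U}, all $n$ and $N$ are available. Then $u(t)\in\Sigma^n$ for small $t$, and hence on $(0,t_*]$, for every $n$.
\end{proof}

\section{Blow-up rates and the proof of Theorem \ref{thm2}}\label{S:end}
\noindent
Let $u$ be a solution given by Proposition \ref{P:exact}. By \eqref{U2}, $\|U\|_{H^1}\lesssim t^{-3}$. So \eqref{close} implies
\begin{equation}\label{same}
M[u]=\int\varrho\,dy,\qquad E[u]=\lim_{t\to0}E[U(t)],\qquad\|\nabla u\|_2=\|\nabla U\|_2+o(1).
\end{equation}

\subsection{The rates}
In the variable $y$,
\begin{equation}\label{kin}
\|\nabla U\|_2^2=\int\varrho\,z\Big(\frac14\chi_t^2+\chi^2(\cD l)^2\Big)dy .
\end{equation}
We have $\chi_t=\frac25\theta^{-3/5}(1+O(\theta^{\sigma/2}))$. By \eqref{count}, $\chi^2(\cD l)^2\in\Gamma^{4/5-2p}=\Gamma^{\sigma-6/5}$. For each $\epsilon>0$, the region $\{g\geq\epsilon\}$ contributes $O(1)$ to \eqref{kin}. Near $\{g=0\}$, the radial part of the measure $\varrho\,dy$ is $\frac15r^4dr$. Consequently, as $t\to0$,
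\begin{equation}\label{rate}
\|\nabla u(t)\|_2^2=\frac{1+o(1)}{125}\,G(t)+O(1),\qquad G(t)=\int_0^2\frac{r^6\,dr}{(t+g(r^2))^{6/5}} .
\end{equation}
It remains to choose $g$.
\smallskip

{\it Case a.} Let $g=0$ on $[0,1]$ and $g(z)=e^{-1/(z-1)}$ for $z$ slightly larger than $1$. This is of type (F), and $t^{6/5}G(t)\to\frac17$ by dominated convergence. Since $\chi\sim\theta^{2/5}$, the particles with $|y|\leq1$ tend to the origin as $t\to0$, and every other particle stays away from it. Thus
\[
m_*(0)=\int_{|y|\leq1}\varrho\,dy=\frac1{25}.
\]
We are free to choose $\varrho$ with arbitrarily small integral over $\{|y|>1\}$. The ratio $m_*(0)/M[u]$ is invariant under \eqref{scale}, so this proves the last assertion of the theorem.
\smallskip

{\it Case b.} Let $g(z)=\exp(-z^{-7/(4\ell)})$ near $0$, which is again of type (F). Then $g(r^2)=t$ at $r_t=|\log t|^{-2\ell/7}$. Fix $\epsilon\in(0,1)$. For $r\leq(1-\epsilon)r_t$ we have $g(r^2)=o(t)$. For $r\geq(1+\epsilon)r_t$ we have $g(r^2)\geq t^{1-c}$ with some $c=c(\epsilon)>0$. Hence
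\[
G(t)=\big(\tfrac17+o(1)\big)\,r_t^7\,t^{-6/5}=\big(\tfrac17+o(1)\big)\,t^{-6/5}|\log t|^{-2\ell}.
\]

{\it Cases c and d.} Let $g(z)=z^k$ near $0$, where $k\geq6$ is an integer or $k\geq k_0$ is real. Here $k_0$ is given by Lemma \ref{L:finite} with $N=N_0$. The substitution $r=t^{1/(2k)}s$ gives
\[
G(t)=t^{\frac7{2k}-\frac65}\Big(\int_0^\infty\frac{s^6\,ds}{(1+s^{2k})^{6/5}}+o(1)\Big).
\]
This is the rate $t^{-\frac35+\frac7{4k}}$, and we can take $\nu_0=\frac35-\frac7{4k_0}$.

\subsection{Prescribing the mass and energy}
Fix one of the functions $g$ above, and assume now that $\varrho=\varrho_0$ on $[0,4]$. By \eqref{newton} and \eqref{kin},
\[
E[U]=\int\varrho\,z\Big(\frac18\chi_t^2+\frac12\chi^2(\cD l)^2-\frac{q}{50\chi^3}\Big)dy .
\]
Step 1 in the proof of Proposition \ref{P:eta} takes place in $\{z\leq2\}$, so we use the same output of that step for all such $\varrho$ and $b$. Step 2 is local in $z$ and integrates from $t=0$. By induction, on $\{z\leq3\}$ the functions $\eta^j$ for two choices of $(\varrho,b)$ coincide for small $t$. The contributions of this region to $E[U]$ therefore differ by $o(1)$.

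On $\{z\geq3\}$ we have $\chi\to1$ and $\chi_t\to\frac25+b$. It follows from \eqref{same} that
\begin{equation}\label{energy}
E[u]=E_0+\int_{z\geq3}\Big(\frac{\varrho\,z}8\Big(\frac25+b\Big)^2+\frac12|\nabla\sqrt\varrho|^2-\frac{\varrho\,z\,q}{50}\Big)dy ,
\end{equation}
where $E_0$ does not depend on $\varrho$ or $b$.

Take $\varrho(z)=\varrho_1(z/L^2)$, with a fixed admissible $\varrho_1$ equal to $\varrho_0$ on $[0,4]$ and with $L\geq1$. Take a fixed $b$ equal to $-\frac25$ on $[4,\infty)$. Then \eqref{same} and \eqref{energy} give
\[
M[u]=c_1L^5,\qquad E[u]=-c_2L^7+O(L^3),\qquad c_1,c_2>0 .
\]
Choose $L$ so large that $M[u]E[u]<ME$. Next, replace $b$ by $b+\lambda b_1$, where $0\neq b_1\in C_c^\infty((4,5))$. The mass does not change, and by \eqref{energy} the energy increases by a positive multiple of $\lambda^2$. So $M[u]E[u]=ME$ for a suitable $\lambda$.

The scaling \eqref{scale} now gives $M[u]=M$ and $E[u]=E$, and it changes only the constant in front of the rate. Reversing time, we obtain the solution claimed in Theorem \ref{thm2}. \qed

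\begin{thebibliography}{99}

\bibitem{AR1} A.~K. Arora and S.~Roudenko. Global behavior of solutions to the focusing generalized Hartree equation. arXiv:1904.05339.

\bibitem{AR2} A.~K. Arora and S.~Roudenko. Threshold solutions for the Hartree equation. arXiv:2210.07344.

\bibitem{BMR21} Y.~Bahri, Y.~Martel, and P.~Rapha\"el. Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations. {\em Ann. Henri Poincar\'e}, 22, 2021.

\bibitem{B00} Y.~Brenier. Convergence of the Vlasov--Poisson system to the incompressible Euler equations. {\em Comm. Partial Differential Equations}, 25, 2000.

\bibitem{C03} T.~Cazenave. {\em Semilinear Schr\"odinger equations}. Courant Lecture Notes 10, AMS, 2003.

\bibitem{CMZ19} T.~Cazenave, Y.~Martel, and L.~Zhao. Finite-time blowup for a Schr\"odinger equation with nonlinear source term. {\em Discrete Contin. Dyn. Syst.}, 39, 2019.

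\bibitem{DS24} R.~Donninger and B.~Sch\"orkhuber. Self-similar blowup for the cubic Schr\"odinger equation. Preprint, 2024.

\bibitem{DM09} T.~Duyckaerts and F.~Merle. Dynamic of threshold solutions for energy-critical NLS. {\em Geom. Funct. Anal.}, 18, 2009.

\bibitem{DR10} T.~Duyckaerts and S.~Roudenko. Threshold solutions for the focusing 3d cubic Schr\"odinger equation. {\em Rev. Mat. Iberoam.}, 26, 2010.

\bibitem{GW10} Y.~Gao and H.~Wu. Scattering for the focusing $\dot H^{1/2}$-critical Hartree equation in energy space. {\em Nonlinear Anal.}, 73, 2010.

\bibitem{GHJ21} Y.~Guo, M.~Had\v zi\'c, and J.~Jang. Continued gravitational collapse for Newtonian stars. {\em Arch. Ration. Mech. Anal.}, 239, 2021.

\bibitem{HPR15} J.~Holmer, G.~Perelman, and S.~Roudenko. A solution to the focusing 3d NLS that blows up on a contracting sphere. {\em Trans. Amer. Math. Soc.}, 367, 2015.

\bibitem{KT98} M.~Keel and T.~Tao. Endpoint Strichartz estimates. {\em Amer. J. Math.}, 120, 1998.

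\bibitem{KLR09} J.~Krieger, E.~Lenzmann, and P.~Rapha\"el. On stability of pseudo-conformal blowup for $L^2$-critical Hartree NLS. {\em Ann. Henri Poincar\'e}, 10, 2009.

\bibitem{KST08} J.~Krieger, W.~Schlag, and D.~Tataru. Renormalization and blow up for charge one equivariant critical wave maps. {\em Invent. Math.}, 171, 2008.

\bibitem{LM99} L.~Lassoued and P.~Mironescu. Ginzburg--Landau type energy with discontinuous constraint. {\em J. Anal. Math.}, 77, 1999.

\bibitem{LL01} E.~H. Lieb and M.~Loss. {\em Analysis}, second edition. AMS, 2001.

\bibitem{M90} F.~Merle. Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity. {\em Comm. Math. Phys.}, 129, 1990.

\bibitem{MR05} F.~Merle and P.~Rapha\"el. Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation. {\em Comm. Math. Phys.}, 253, 2005.

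\bibitem{MR08} F.~Merle and P.~Rapha\"el. Blow up of the critical norm for some radial $L^2$ super critical nonlinear Schr\"odinger equations. {\em Amer. J. Math.}, 130, 2008.

\bibitem{MRRS22} F.~Merle, P.~Rapha\"el, I.~Rodnianski, and J.~Szeftel. On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations. {\em Invent. Math.}, 227, 2022.

\bibitem{MRS10} F.~Merle, P.~Rapha\"el, and J.~Szeftel. Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations. {\em Geom. Funct. Anal.}, 20, 2010.

\bibitem{MRS14} F.~Merle, P.~Rapha\"el, and J.~Szeftel. On collapsing ring blow-up solutions to the mass supercritical nonlinear Schr\"odinger equation. {\em Duke Math. J.}, 163, 2014.

\bibitem{OT91} T.~Ogawa and Y.~Tsutsumi. Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation. {\em J. Differential Equations}, 92, 1991.

\bibitem{YRZ20} K.~Yang, S.~Roudenko, and Y.~Zhao. Stable blow-up dynamics in the $L^2$-critical and $L^2$-supercritical generalized Hartree equation. {\em Stud. Appl. Math.}, 145, 2020.

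\bibitem{ZK86} V.~E. Zakharov and E.~A. Kuznetsov. Quasiclassical theory of three-dimensional wave collapse. {\em Sov. Phys. JETP}, 64, 1986.

\bibitem{Z22} T.~Zhou. Threshold solutions for the focusing generalized Hartree equations. arXiv:2204.01567.

\end{thebibliography}

\end{document}
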